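\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage[linesnumbered,boxed,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{restated}{Theorem~\ref{thm:main}}

\newcommand{\topic}[1]{\vspace{0.2cm}\noindent{\bf #1:}}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An Almost-Linear Time Approximation Scheme\\ For Length-Bounded Flows}
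\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many routing problems ask for a large flow that uses only short paths. In the \emph{length-bounded flow} problem, we are given a directed graph with $m$ edges, integer capacities at most $U$ and integer lengths, and we want a maximum $s$--$t$ flow on paths of length at most $L$. The problem is NP-hard. The classical approximation schemes take at least quadratic time, and the scheme of Haeupler, Hershkowitz and Saranurak~\cite{hhs} takes $\tilde O(m\cdot\poly(L,1/\e))$ time.

We give a deterministic $(1-\e)$-approximation algorithm with running time $m^{1+o(1)}\cdot\poly(\log(UL),1/\e)$. It is \emph{single-criterion}: neither the length bound nor the capacities are relaxed. It also finds a near-optimal fractional length-bounded cut, and it handles $k$ commodities with an extra factor of $k$. Our starting point is the idea of \emph{representative sequences}, which Huang, Jin, Li and Wang~\cite{hjlw} used for tree sparsity. We replace the $L+1$ possible arrival lengths at each vertex by polylogarithmically many representatives, and reduce the problem to polylogarithmically many min-cost flow computations.
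\end{abstract}

\section{Introduction}

We study the \emph{maximum length-bounded flow} problem. The input is a directed graph $G=(V,E)$ with $n$ vertices and $m$ edges, two vertices $s\neq t$, and an integer $L\geq1$. Each edge $e$ has a capacity $u_e\in\{1,\ldots,U\}$ and a length $\ell_e\in\{0,\ldots,L\}$. We assume that no vertex is isolated. A \emph{path} is a walk without repeated vertices. For a function $y$ on the edges and a walk $P$, we write $y(P)$ for the sum of $y$ along $P$, counted with multiplicity.

\begin{defn}[Length-Bounded Flow]
A flow $f$ assigns a nonnegative amount $f(P)$ to each $s$--$t$ walk $P$. Its value is $|f|=\sum_P f(P)$. It is feasible if the total amount crossing each edge $e$, counted with multiplicity, is at most $u_e$. It is $L$-bounded if $f(P)=0$ whenever $\ell(P)>L$. We write $\OPT$ for the largest value of a feasible $L$-bounded flow.
\end{defn}

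Deleting cycles increases neither lengths nor loads, so allowing walks in place of paths does not change $\OPT$.

\begin{defn}[Fractional Length-Bounded Cut]
A fractional $L$-bounded cut is a vector $y\in\mathbb{R}_{\geq0}^E$ with $y(P)\geq1$ for every $s$--$t$ walk of length at most $L$. Its cost is $\sum_e u_ey_e$.
\end{defn}

By linear programming duality, the minimum cost of such a cut equals $\OPT$.

\topic{The Open Problem}
Without the length bound, a maximum flow can be found in almost-linear time~\cite{cklpps,det}. With it, the problem is NP-hard~\cite{baieretal}, and two kinds of approximation schemes are known. The first kind augments along one path at a time and takes $\Omega(m^2)$ time in the worst case~\cite{baier,akv}. The second kind augments along many paths at once and takes $\tilde O(m\cdot\poly(L,1/\e))$ time~\cite{hhs}. Neither is almost linear when $L=n^{\Omega(1)}$, even if all lengths are $1$. This leaves open whether the polynomial dependence on $L$ in~\cite{hhs} can be made polylogarithmic while the dependence on $m$ stays almost linear. We show that it can, for sequential algorithms.

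\subsection{Representing a Length-Bounded Flow}

We cannot list the paths of a flow in almost-linear time. If a long path of large capacity is followed by many parallel unit edges, then every near-optimal flow uses $\Omega(m)$ paths with $\Omega(n)$ edges each. Edge loads alone are not enough either, since recovering short paths from them is NP-hard~\cite{baieretal}. We therefore describe a flow by a Markov chain.

\begin{defn}[Generator]
A generator for $G$ consists of a directed network $\calN$, an ordinary flow $f$ of value $1$ on its arcs, and a partial map from its arcs to $E$. No arc enters the source or leaves the sink of $\calN$, and the map takes each source--sink walk of $\calN$ to an $s$--$t$ walk of $G$. The \emph{load} $g_e$ is the total flow on the arcs mapped to $e$. To obtain the \emph{random walk} $\bP$, start at the source, repeatedly take an outgoing arc $\alpha$ with probability proportional to $f_\alpha$ until the sink is reached, and map the result to $G$.
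\end{defn}

The walk $\bP$ is finite with probability $1$, and it crosses $e$ at most $g_e$ times in expectation (Lemma~\ref{lm:walk}). Let $F$ be a number with $Fg_e\leq u_e$ for all $e$. Then the generator and $F$ \emph{represent} the feasible $L$-bounded flow that puts $F\cdot\Pr[\bP=P]$ on each walk $P$ with $\ell(P)\leq L$, and nothing on longer walks. To sample from this flow, we run the walk and reject it if it is too long.

\subsection{Our Contributions and Techniques}

\begin{thm}[Almost-linear time length-bounded flow]
\label{thm:main}
For every $\e\in(0,1/2)$, there is a deterministic algorithm with running time $m^{1+o(1)}\cdot(\e^{-1}\log(2UL))^{O(1)}$ that returns a feasible $L$-bounded flow $f$ and a fractional $L$-bounded cut $y$ with
\[
|f|\;\geq\;(1-\e)\sum_e u_ey_e\;\geq\;(1-\e)\OPT .
\]
The cut is explicit. If $\OPT>0$, the flow is represented by a generator whose walk is rejected with probability at most $\e$.
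\end{thm}

The problem contains approximate directed maximum flow, by taking all lengths to be zero. In our bound, everything beyond $m\cdot\poly(\e^{-1},\log(mUL))$ comes from a black-box min-cost flow algorithm. The exponent of the polynomial is large, and we have not tried to optimize it. Appendix~\ref{sec:extend} proves the following extensions.

\begin{corollary}
\label{cor:extend}
Theorem~\ref{thm:main} also holds for undirected graphs and for vertex capacities. With an extra factor of $k$ in the running time, it holds for the maximum total flow of $k$ commodities, each with its own length bound at most $L$. For one commodity and unit capacities, a randomized algorithm with the same expected running time outputs, with high probability, a $(1-\e)$-approximate flow as an explicit list of paths.
\end{corollary}

\topic{Representative Sequences}
The exact formulation of the problem has one copy of each vertex for each arrival length $0,\ldots,L$. Huang et al.~\cite{hjlw} face a similar table in the tree sparsity problem, with one entry per node for each size budget. They keep only a short representative sequence, with one entry for each approximate objective value. Each entry records its size exactly, so their solutions respect the budget.

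We apply this idea to the dual weights $w$ of a multiplicative weights method. Each vertex keeps one arrival length for each rounded value of $w$. Two new difficulties arise. Our paths may have $n$ edges, so we cannot spread the error over logarithmically many levels. Also, a flow needs many paths, and not just the representative ones. In Section~\ref{sec:rs} we therefore use the representatives as \emph{vertex potentials}. Suppose that no path of small weight is shorter than $L-\Delta$. We show that, along every feasible path of slightly smaller weight, the absolute values of the reduced lengths sum to only about $\Delta$, however large $L$ is.

\topic{Pricing the Rounding Errors}
Reduced lengths of this kind can be rounded at random to a coarse grid. This gives a network with few layers and two arcs per edge and layer, one rounding up and one rounding down. An arbitrary flow in this network may always round down. But if a flow uses the two arcs in nearly the right proportions, then its rounding errors nearly form a martingale, and most of its walks have almost the claimed length. In Section~\ref{sec:signed} we enforce the proportions by putting prices on the arcs and solving a small number of min-cost flow problems.

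\topic{Meeting the Length Bound Exactly}
Together, these tools route flow with an additive length error much smaller than $\Delta$. Such an error is harmless when we aim at paths of length about $L-\Delta/2$. We route flow and raise weights until no such path has small weight, and then we halve $\Delta$. After $O(\log L)$ halvings, no feasible path has small weight. Section~\ref{sec:flow} gives the details.

\subsection{Related Work}

Baier et al.~\cite{baieretal} studied the complexity of length-bounded flows and cuts. Baier~\cite{baier} gave an approximation scheme for general lengths, and Altmanov\'a, Kolman and Voborn\'ik~\cite{akv} gave a combinatorial one that takes $\tilde O(m^2L/\e^2)$ time for unit lengths. Haeupler, Hershkowitz and Saranurak~\cite{hhs} obtained their bound by routing a whole batch of light paths in each iteration. Their algorithm also works in parallel and distributed models, which we do not address. Fleischer and Skutella~\cite{fs} used length-bounded flows, and time-expanded networks with rounded lengths, to approximate flows over time.

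Finding a single light path of length at most $L$ is the \emph{restricted shortest path} problem. The classical approximation schemes~\cite{hassin,lr} take $\Omega(mn)$ time. Faster bicriterion algorithms appear in~\cite{bernstein,abk}, and Ashvinkumar~\cite{ash} recently gave a deterministic near-linear time approximation algorithm for directed graphs. Such an oracle alone does not give Theorem~\ref{thm:main}, because the path-by-path method calls it $\tilde\Theta(m/\e^2)$ times. Our table in Section~\ref{sec:table} is an approximate restricted shortest path table. We claim no novelty for computing one in near-linear time, and our construction may overlap with that of~\cite{ash}. We give it in full because we need an inequality that holds edge by edge.

We use several other known ideas. The outer loop is the method of Garg and K\"onemann~\cite{gk}, with the phases of Fleischer~\cite{fleischer} and with batches as in~\cite{hhs}. Scaling with reduced lengths goes back to Gabow~\cite{gabow}. Random rounding of delays was used for constrained paths by Chen, Song and Sahni~\cite{css}, and our penalties are pessimistic estimators in the sense of Raghavan~\cite{raghavan}. Lemma~\ref{lm:price} is a piecewise linear form of dual averaging with the entropy regularizer~\cite{nesterov}. Pricing a side constraint inside a min-cost flow is Lagrangian relaxation, which~\cite{hjlw} also uses, with a single price. The only nonelementary result that our proofs rely on is the following.

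\begin{thm}[van den Brand et al.~\cite{det}, building on~\cite{cklpps}]
\label{thm:mcf}
Consider a directed network with $m'$ arcs whose demands, capacities and costs are integers of absolute value at most $\Omega$, where $\Omega\geq2$. An exact min-cost flow can be computed deterministically in $(m')^{1+o(1)}\log^2\Omega$ time.
\end{thm}

\section{Representative Sequences of Arrival Lengths}
\label{sec:rs}

In this section we fix rational weights $w_e\geq0$, a threshold $\theta>0$, and an accuracy $\gamma$ such that $1/\gamma$ is a positive integer. Let
\[
\beta=\gamma/20,\qquad \Lambda=\ceil{\ln(L+2)},\qquad N=\Lambda/\beta^2,\qquad x_e=Nw_e/\theta .
\]
The \emph{unbiased rounding} of a real number $x$ is the random integer $r\in\{\floor{x},\ceil{x}\}$ with $\E r=x$.

\subsection{Computing the Sequences}
\label{sec:table}

We build a table with a cell $(v,j)$ for each $v\in V$ and $0\leq j\leq2N$. A cell is either empty or holds one \emph{label} $(d,a)$, where $d$ is the length of an $s$--$v$ walk and $a>0$ is a \emph{penalty}. The \emph{key} $\kappa(v,j)$ is $d+a$, or $L+2$ if the cell is empty. We call $\kappa(v,0),\ldots,\kappa(v,2N)$ the \emph{representative sequence} of $v$.

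\topic{\textsf{Representatives}$(w,\theta,\gamma)$}
Initially $(s,0)$ holds $(0,1)$, and all other cells are empty. We handle the columns $j=0,\ldots,2N$ in order. While column $j$ has an unprocessed nonempty cell, we \emph{process} such a cell $(v,j)$ of smallest key, as follows. Let $(d,a)$ be its label. For each edge $e=(v,v')$ and each $r\in\{\floor{x_e},\ceil{x_e}\}$ with $j+r\leq2N$, we offer the label
\[
\Bigl(d+\ell_e,\ \tfrac1n\bigl\lceil na\,(1+\beta(x_e-r))\bigr\rceil\Bigr)
\]
to the cell $(v',j+r)$. That cell takes the new label if this strictly lowers its key.

\begin{lemma}
\label{lm:table}
\textsf{Representatives} uses $O(Nm\log n)$ arithmetic operations. At the end $\kappa(s,0)=1$, and the following hold.
\begin{enumerate}
\item[(a)] Let $e=(v,v')$ and $j+\ceil{x_e}\leq2N$. If $r$ is the unbiased rounding of $x_e$, then $\E\,\kappa(v',j+r)\leq\kappa(v,j)+\ell_e+1/n$.
\item[(b)] If $(v,j)$ is nonempty, then some $s$--$v$ walk $Q$ has $\ell(Q)\leq\kappa(v,j)$ and $x(Q)\leq j+\gamma N/2$.
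\end{enumerate}
\end{lemma}

\begin{proof}
An offer within a column has $r=0$, so its key is at least the key of the cell being processed. As in Dijkstra's algorithm, the cells of a column are therefore processed in nondecreasing order of key, and a processed cell never changes. This gives the operation count and $\kappa(s,0)=1$.

All keys are at most $L+2$, so (a) holds if $(v,j)$ is empty. Otherwise $\kappa(v',j+r)$ is at most the offered key, which is at most $d+\ell_e+a(1+\beta(x_e-r))+1/n$. Taking expectations gives (a).

For (b), trace the label back to $(s,0)$. We get a walk $Q$ of length $d$ and a rounded value $r_e$ for each of its steps, with $\sum r_e=j$ and $L+2>a\geq\prod(1+\beta(x_e-r_e))$. We have $\ln(1+y)\geq y-y^2$ for $|y|\leq1/2$, and $(x_e-r_e)^2\leq|x_e-r_e|\leq x_e+r_e$. Hence
\[
\beta^2N=\Lambda\geq\beta(x(Q)-j)-\beta^2(x(Q)+j).
\]
Since $j\leq2N$, this gives $x(Q)\leq j+\frac{2\beta j+\beta N}{1-\beta}\leq j+10\beta N=j+\gamma N/2$.
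\end{proof}

\subsection{Using the Sequences as Potentials}

\begin{defn}[Lifted Graph]
Let $L'\leq L$. The lifted graph $H$ has a node for every cell, empty or not, together with a source $s^*$ and a sink $t^*$. For each edge $e=(v,v')$, each $j$ and each $r\in\{\floor{x_e},\ceil{x_e}\}$ with $j+r\leq2N$, it has a copy of $e$ from $(v,j)$ to $(v',j+r)$, with reduced length $\ell_e+\kappa(v,j)-\kappa(v',j+r)$. It also has an edge from $s^*$ to $(s,0)$ with reduced length $-\kappa(s,0)$, and an edge from each $(t,j)$ to $t^*$ with reduced length $\kappa(t,j)-L'$.
\end{defn}

Every $s^*$--$t^*$ walk in $H$ projects to an $s$--$t$ walk $P$ in $G$, and we call it a \emph{lift} of $P$. Its reduced lengths telescope to exactly $\ell(P)-L'$. The next lemma is the main structural step.

\begin{lemma}
\label{lm:lift}
Let $\Delta\geq1$. Suppose that every $s$--$t$ walk of weight at most $(1+\gamma)\theta$ has length at least $L-\Delta$. Then every $s$--$t$ path $P$ with $w(P)\leq\theta$ and $\ell(P)\leq L'$ has a lift on which the absolute values of the reduced lengths sum to at most $30\Delta/\gamma$.
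\end{lemma}

\begin{proof}
Let $P$ have vertices $v_0,\ldots,v_h$ and edges $e_1,\ldots,e_h$, and let $P_i$ be its prefix ending at $v_i$. We have $h<n$ and $x(P)\leq N$. Put $S=\gamma N/4$ and $\mu=(\Delta+2)/S$, and note that $S+1\leq\gamma N/2$. We choose columns $j_0=0,j_1,\ldots,j_h$ one at a time. Write
\[
Y_i=\kappa(v_i,j_i)-\ell(P_i)+\mu\,(j_i-x(P_i)),
\]
so that $Y_0=1$. We maintain $j_i\leq x(P_i)+S$ and $Y_i\leq Y_{i-1}+1/n$.

Suppose that $j_{i-1}$ has been chosen. Both roundings $r$ of $x_{e_i}$ satisfy $j_{i-1}+r\leq x(P_i)+S+1\leq2N$. By Lemma~\ref{lm:table}(a), the unbiased choice $j_i=j_{i-1}+r$ gives $\E Y_i\leq Y_{i-1}+1/n$. Fix an outcome with $Y_i\leq Y_{i-1}+1/n$. Then $Y_i\leq2$. We claim that
\begin{equation}
\label{eq:lower}
\kappa(v_i,j_i)+\ell(P)-\ell(P_i)\geq L-\Delta .
\end{equation}
This is clear if the cell is empty. Otherwise, take the walk $Q$ from Lemma~\ref{lm:table}(b) and continue it along $P$ from $v_i$ to $t$. The resulting walk has $x$-value at most $j_i+\gamma N/2+N-x(P_i)\leq(1+\gamma)N$. By assumption its length is at least $L-\Delta$, which proves \eqref{eq:lower}.

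Since $\ell(P)\leq L$, inequality \eqref{eq:lower} gives $\kappa(v_i,j_i)-\ell(P_i)\geq-\Delta$. Together with $Y_i\leq2$, this gives $\mu(j_i-x(P_i))\leq\Delta+2$. Thus $j_i\leq x(P_i)+S$, and the induction continues.

Now consider the lift through these cells. The copy of $e_i$ has reduced length
\[
Y_{i-1}-Y_i+\mu\,(j_i-j_{i-1}-x_{e_i})\;\geq\;-1/n-\mu x_{e_i}.
\]
The edge leaving $s^*$ has reduced length $-1$. The edge entering $t^*$ has reduced length at least $-\Delta$, by \eqref{eq:lower} with $i=h$. So the negative reduced lengths have total absolute value at most
\[
2+\mu N+\Delta=(\Delta+2)(1+4/\gamma)\leq15\Delta/\gamma .
\]
All the reduced lengths sum to $\ell(P)-L'\leq0$. Hence the positive ones also total at most $15\Delta/\gamma$.
\end{proof}

\section{Flows with Signed Lengths of Small Variation}
\label{sec:signed}

Lemma~\ref{lm:lift} produces lengths that may be negative but have a small total absolute value. In this section we route flow under such lengths, with a small additive error. We begin with a basic property of generators.

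\begin{lemma}
\label{lm:walk}
In a generator, let $o(v)$ be the total flow leaving a node $v$ other than the sink. The random walk visits $v$ at most $o(v)$ times in expectation. Hence it crosses each arc $\alpha$ at most $f_\alpha$ times in expectation, and it reaches the sink with probability $1$.
\end{lemma}

\begin{proof}
By flow conservation, each node other than the sink that the walk reaches has $o(v)>0$. Let $\nu_i(v)$ be the expected number of visits to $v$ among the first $i$ positions, so $\nu_0=0$. By induction and conservation,
\[
\nu_{i+1}(v)=[v\text{ is the source}]+\sum_{\alpha=(v',v):\,f_\alpha>0}\nu_i(v')\frac{f_\alpha}{o(v')}\leq o(v).
\]
The other two claims follow, the last one because the expected number of steps is finite.
\end{proof}

\subsection{Enforcing Side Constraints by Prices}

Let $\calK$ be the set of source--sink flows of value $1$ in a network whose capacities are at most $1$. These flows may contain cycles. Assume that $\calK\neq\emptyset$. Fix numbers $\omega_\alpha\geq0$ on the arcs and a margin $\tau\in(0,1)$, and write $\|f\|=\sum_\alpha\omega_\alpha|f_\alpha|$.

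Let $\Gamma=\ceil{12/\tau}$ and $I=\ceil{\log_2(8(1+\sum_\alpha\omega_\alpha)/\tau)}$. The \emph{breakpoints} $b_1<\cdots<b_{I\Gamma}$ are the numbers $2^{-i}(1+j/\Gamma)$ with $1\leq i\leq I$ and $0\leq j<\Gamma$. Consecutive terms of $b_1,\ldots,b_{I\Gamma},1$ have ratio at most $1+1/\Gamma$. Define
\[
\phi(y)=\sum_{l=1}^{I\Gamma}\max\{0,y-b_l\},\qquad \Phi(f)=\sum_\alpha\omega_\alpha\phi(f_\alpha).
\]
For a price vector $\pi$, let $\mathsf{Best}(\pi)$ be a minimizer of $\ip{\pi}{f}+\Phi(f)$ over $\calK$. The function $\phi$ is convex and piecewise linear. So computing $\mathsf{Best}(\pi)$ is a min-cost flow problem in which each arc $\alpha$ is replaced by at most $I\Gamma+1$ parallel arcs, one for each piece, with costs $\pi_\alpha+l\omega_\alpha$ for $0\leq l\leq I\Gamma$.

\begin{lemma}
\label{lm:price}
Let $\pi^0=0$, $f^i=\mathsf{Best}(\pi^i)$ and $\pi^{i+1}=\pi^i+d^i$, where $|d^i_\alpha|\leq\omega_\alpha$ for all $\alpha$. Suppose that some $f^*\in\calK$ satisfies $\ip{d^i}{f^i-f^*}\geq\tau(1+\|f^i\|)$ for $i=0,\ldots,T-1$. Then $T\leq2I\Gamma\|f^*\|/\tau$.
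\end{lemma}

\begin{proof}
We first show that $f=f^i$ and $f'=f^{i+1}$ are close. By optimality, there are subgradients $\sigma_\alpha$ of $\phi$ at $f_\alpha$ and $\sigma'_\alpha$ of $\phi$ at $f'_\alpha$ such that
\[
\sum_\alpha(\pi^i_\alpha+\omega_\alpha\sigma_\alpha)(f'_\alpha-f_\alpha)\geq0,\qquad
\sum_\alpha(\pi^i_\alpha+d^i_\alpha+\omega_\alpha\sigma'_\alpha)(f_\alpha-f'_\alpha)\geq0 .
\]
Adding these inequalities gives
\begin{equation}
\label{eq:stable}
\sum_\alpha\omega_\alpha(\sigma_\alpha-\sigma'_\alpha)(f_\alpha-f'_\alpha)\leq\ip{d^i}{f-f'}\leq\|f-f'\| .
\end{equation}
Call $\alpha$ \emph{far} if at least two breakpoints lie strictly between $f_\alpha$ and $f'_\alpha$, and \emph{near} otherwise. Every term on the left of \eqref{eq:stable} is nonnegative, and the term of a far arc is at least $2\omega_\alpha|f_\alpha-f'_\alpha|$. So the far arcs account for at most half of $\|f-f'\|$.

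Consider a near arc. If the smaller of $f_\alpha,f'_\alpha$ is below $b_1$, then the larger is at most $b_2\leq2^{1-I}$. Otherwise their ratio is at most $(1+1/\Gamma)^2\leq1+3/\Gamma$. In both cases $|f_\alpha-f'_\alpha|\leq3f_\alpha/\Gamma+2^{1-I}$. Therefore
\[
\|f^i-f^{i+1}\|\leq\frac{6\|f^i\|}{\Gamma}+2^{2-I}\sum_\alpha\omega_\alpha\leq\frac\tau2\,(1+\|f^i\|).
\]

Now let $\Psi_i=\ip{\pi^i}{f^*}+\Phi(f^*)-\ip{\pi^i}{f^i}-\Phi(f^i)$. We have $\Psi_i\geq0$ and $\Psi_0\leq\Phi(f^*)\leq I\Gamma\|f^*\|$. Under the prices $\pi^i$, the flow $f^i$ is at least as good as $f^{i+1}$. Hence
\[
\Psi_{i+1}\leq\Psi_i+\ip{d^i}{f^*-f^{i+1}}\leq\Psi_i-\tau(1+\|f^i\|)+\|f^i-f^{i+1}\|\leq\Psi_i-\tau/2 ,
\]
and the bound on $T$ follows.
\end{proof}

\subsection{An Algorithm for Signed Lengths}

Let $H$ be a directed multigraph with $m_H$ nodes and edges in total, a source $s^*$ with no entering edge, and a sink $t^*$ with no leaving edge. Each edge $e$ has a capacity $c_e\in(0,1]$, a cost $q_e\geq0$ and a signed length $z_e$. For an integer $\Omega\geq2$, all these numbers are multiples of $1/\Omega$ of absolute value at most $\Omega$. Let $K$ and $1/\delta$ be positive integers, and put $B=400K/\delta$ and $R=B(K+1)$.

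\begin{defn}[Witness]
A witness is a probability distribution on $s^*$--$t^*$ paths that uses each edge $e$ with probability at most $c_e$, and in which every path $P$ satisfies $q(P)\leq1$, $z(P)\leq0$ and $\sum_{e\in P}|z_e|\leq K$.
\end{defn}

\begin{lemma}
\label{lm:signed}
In $m_H^{1+o(1)}(K\delta^{-1}\log(2\Omega))^{O(1)}$ time, we can deterministically either report correctly that there is no witness, or return a generator for $H$ with
\[
g_e\leq(4R+4)\,c_e\ \text{ for all }e,\qquad\sum_eq_eg_e\leq1+\delta,\qquad\Pr[z(\bP)>1]\leq\delta .
\]
\end{lemma}

\begin{proof}
\topic{Step 1: The layered network}
The network $\calN$ has a node $(v,i)$ for each node $v$ of $H$ and each layer $i\in\{-R,\ldots,R\}\cup\{\infty\}$. For each edge $e=(v,v')$ and each layer $i$, it has two \emph{twin} arcs leaving $(v,i)$, one for each $r\in\{\floor{Bz_e},\floor{Bz_e}+1\}$. The arc enters $(v',i+r)$ if $i\neq\infty$ and $|i+r|\leq R$, and it enters $(v',\infty)$ otherwise. This arc $\alpha$ is mapped to $e$. It has capacity $c_e$, cost $q_\alpha=q_e$, and \emph{error} $\xi_\alpha=z_e-r/B$, so $|\xi_\alpha|\leq1/B$. There are $4R+4$ arcs mapped to each edge.

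An arc is \emph{bad} if it enters $(t^*,i)$ with $i=\infty$ or $i>B/2$. Let $\chi$ be the indicator vector of the bad arcs. The source is $(s^*,0)$, and we merge all nodes $(t^*,i)$ into one sink. For a flow $f$, the \emph{drift} of a pair of twins $\alpha,\alpha'$ is $\xi_\alpha f_\alpha+\xi_{\alpha'}f_{\alpha'}$. We set $\omega_\alpha=|\xi_\alpha|+q_\alpha+\chi_\alpha$.

\topic{Step 2: A witness gives a flow without drift}
Draw $P$ from a witness. Follow it through $\calN$, using an independent unbiased rounding of $Bz_e$ on each edge. Let $f^*_\alpha$ be the probability of using $\alpha$. Then $f^*\in\calK$ and $\ip{q}{f^*}\leq1$. The rounding of an edge is independent of the layer in which we reach its tail, so every pair of twins has drift zero.

Let $p$ be the fractional part of $Bz_e$. Then $p(1-p)\leq\min\{p,1-p\}\leq B|z_e|$. So the error on $e$ has expected absolute value $2p(1-p)/B\leq2|z_e|$ and variance $p(1-p)/B^2\leq|z_e|/B$. The first bound gives $\|f^*\|\leq2K+2\leq4K$. By the second bound and Kolmogorov's inequality, with probability at least $1-4K/B$ all partial sums of the errors lie in $[-1/2,1/2]$. In that event, every layer visited has absolute value at most $B(K+1/2)\leq R$, and the last layer is at most $B(z(P)+1/2)\leq B/2$. Hence $\ip{\chi}{f^*}\leq4K/B=\delta/100$.

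\topic{Step 3: Searching for a flow of small drift}
If $\calK=\emptyset$, there is no witness. Otherwise we run the process of Lemma~\ref{lm:price} with $\tau=\delta/(108K)$. We apply the following tests, in order, to $f=f^i$. The first test that fails determines $d^i$.
\begin{enumerate}
\item $\|f\|\leq8K$. If this fails, let $d^i=\omega$.
\item $\ip{q}{f}\leq1+\delta$. If this fails, let $d^i=q$.
\item $\ip{\chi}{f}\leq\delta/3$. If this fails, let $d^i=\chi$.
\item The positive drifts sum to at most $\delta/12$. If this fails, let $d^i$ equal $\xi$ on the twins of positive drift, and $0$ elsewhere.
\end{enumerate}
If all four tests pass, we return $\calN$ and $f$.

Suppose that a witness exists. If Test 1 fails, then $\ip{d^i}{f-f^*}\geq\|f\|-4K\geq\|f\|/2\geq\tau(1+\|f\|)$. If a later test fails, then $1+\|f\|\leq9K$, and Step 2 gives $\ip{d^i}{f-f^*}\geq\delta/12\geq\tau(1+\|f\|)$. By Lemma~\ref{lm:price}, at most $8KI\Gamma/\tau$ rounds fail. So if more rounds than this fail, we stop and report that there is no witness.

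Each round solves a min-cost flow problem with $O(m_HRI\Gamma)$ arcs. Its capacities are multiples of $1/(\Omega\Gamma2^I)$, and its costs are multiples of $1/(\Omega B)$. After scaling, they are integers with $O(\log(m_H\Omega K/\delta))$ bits, and $I$ is of the same order. Theorem~\ref{thm:mcf} gives the running time.

\topic{Step 4: A flow that passes the tests has short walks}
The bounds on the loads and on the cost are immediate. If the walk does not end with a bad arc, then its integers $r$ sum to at most $B/2$. In that case $z(\bP)\leq1/2+\Xi$, where $\Xi$ is the sum of the errors along the walk.

Write $\Xi=A+Z$, where $A$ is the sum, over all steps, of the conditional expectation of the next error. At a node $v$, this expectation is at most the sum of the positive drifts of the twins leaving $v$, divided by $o(v)$. By Lemma~\ref{lm:walk} and Test 4, $\E\max\{A,0\}\leq\delta/12$. So $\Pr[A>1/4]\leq\delta/3$.

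The remainder $Z$ is the final value of a martingale of mean zero. By the orthogonality of its increments, Fatou's lemma, Lemma~\ref{lm:walk} and Test 1,
\[
\E Z^2\leq\sum_\alpha\xi_\alpha^2f_\alpha\leq\|f\|/B\leq8K/B .
\]
So $\Pr[Z>1/4]\leq128K/B\leq\delta/3$. Finally, by Test 3, the walk ends with a bad arc with probability at most $\delta/3$. Outside these three events, we have $z(\bP)\leq1$.
\end{proof}

\section{Length-Bounded Flows}
\label{sec:flow}

We assume that some $s$--$t$ path has length at most $L$, since otherwise we return $f=0$ and $y=0$. We double all lengths and replace $L$ by $2L+1$. This does not change which walks are feasible, and now every feasible walk has length at most $L-1$. We also assume that $1/\e$ is an integer with $1/\e\geq10$. Let $k_1$ and $k_2$ be the smallest integers with $2^{k_1}>L$ and $2^{k_2}>mU$, and put
\[
\gamma=\frac{\e}{2k_1k_2},\qquad\delta=\gamma/8,\qquad K=30/\gamma^2,\qquad\rho=(4N+2)(4R+4).
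\]
Here $N$ is as in Section~\ref{sec:rs} and $R$ is as in Section~\ref{sec:signed}. We call a quantity \emph{small} if it is $(\e^{-1}\log(mUL))^{O(1)}$. The numbers $1/\gamma$, $K$ and $\rho$ are small.

\subsection{Routing a Batch of Light Paths}

Let $\calP_w(\theta,L')$ be the set of $s$--$t$ walks with $w(P)\leq\theta$ and $\ell(P)\leq L'$. Let $\val_w(\theta,L')$ be the largest value of a feasible flow on these walks. Raising weights can only shrink $\calP_w(\theta,L')$. The set is closed under deleting cycles, and all capacities are at least $1$. So if $\val_w(\theta,L')<1$, then $\calP_w(\theta,L')$ is empty.

\begin{lemma}
\label{lm:route}
Let $\Delta$, $M$ and the weights $w_e$ be positive integers, and let $\theta>0$ and $L'\leq L$ be rationals, all with a small number of bits. Suppose that $\calP_w((1+\gamma)\theta,L-\Delta)$ is empty. There is a deterministic procedure $\mathsf{Route}(w,\theta,\Delta,L',M)$, with running time $m^{1+o(1)}$ times a small factor, that either reports correctly that $\val_w(\theta,L')<M$, or returns a generator for $G$ such that
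\begin{enumerate}
\item[(a)] $g_e\leq\rho u_e/M$ for all $e$, and $\sum_ew_eg_e\leq(1+\delta)\theta$;
\item[(b)] $\Pr[\ell(\bP)>L'+\gamma\Delta]\leq\delta$;
\item[(c)] $\Pr[\bP\in\calP_w((1+\gamma)\theta,L'+\gamma\Delta)]\geq\gamma/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Compute the representative sequences and the lifted graph $H$. Give each copy of $e$ the capacity $\min\{1,u_e/M\}$ and the cost $w_e/\theta$. Give the edges at $s^*$ and $t^*$ capacity $1$ and cost $0$. Let the signed length $z$ of an edge be its reduced length divided by $\gamma\Delta$. All keys are multiples of $1/n$, so these numbers have a common denominator with a small number of bits. We apply Lemma~\ref{lm:signed}.

Suppose that $\val_w(\theta,L')\geq M$. Take a feasible flow of value $M$ on paths in $\calP_w(\theta,L')$, divide it by $M$, and lift each path by Lemma~\ref{lm:lift}. The result is a witness. So if there is no witness, we may report that $\val_w(\theta,L')<M$.

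Otherwise we obtain a generator for $H$, and we project it to $G$. Each edge of $G$ has at most $4N+2$ copies in $H$, which gives (a). A lift of $P$ has signed length $(\ell(P)-L')/(\gamma\Delta)$, which gives (b). By Lemma~\ref{lm:walk} and (a), $\E\,w(\bP)\leq(1+\delta)\theta$. By Markov's inequality and (b), the probability in (c) is at least $1-\frac{1+\delta}{1+\gamma}-\delta\geq\frac{7\gamma}{16}-\frac\gamma8\geq\frac\gamma4$.
\end{proof}

\subsection{A Single-Criterion Approximation Algorithm}

Let $w_0=\rho mU/\e^2$ and $W_{\max}=w_0(2mU)^{1/\e}$. At any time, let $W=\sum_eu_ew_e$. Algorithm~\ref{alg:main} gives the whole procedure. An iteration of the outer loop is a \emph{phase}, an iteration of the loop over $M$ is a \emph{stage}, and an iteration of the innermost loop is a \emph{push}.

\begin{algorithm}[ht]
\caption{LengthBoundedFlow}
\label{alg:main}
$\lambda\leftarrow w_0$; \ $w_e\leftarrow w_0$ and $X_e\leftarrow0$ for all $e$\;
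\While{true}{
  $\theta\leftarrow(1+\e)^2\lambda$\;
  \For{$\Delta=2^{k_1},2^{k_1-1},\ldots,2$}{
    $L'\leftarrow L$\;
    \For{$M=2^{k_2-1},2^{k_2-2},\ldots,1$}{
      $\theta\leftarrow\theta/(1+\gamma)$; \ $L'\leftarrow L'-\gamma\Delta$\;
      \While{$\mathsf{Route}(w,\theta,\Delta,L',M)$ returns a generator, with loads $g$}{
        Record the vector $w/\lambda$, and record the generator with the amount $\eta=M/\rho$\;
        $X_e\leftarrow X_e+\eta g_e$ and $w_e\leftarrow\ceil{w_e(1+\e\eta g_e/u_e)}$ for all $e$\;
        \lIf{$W\geq W_{\max}$}{stop}
      }
    }
  }
  $\lambda\leftarrow(1+\e)\lambda$\;
}
\end{algorithm}

\begin{lemma}
\label{lm:invariant}
Every call of $\mathsf{Route}$ satisfies the emptiness assumption of Lemma~\ref{lm:route}. At all times, $w/\lambda$ is a fractional $L$-bounded cut.
\end{lemma}

\begin{proof}
Fix a phase. We show by induction that $\calP_w(\theta,L-\Delta)$ is empty when the iteration for $\Delta$ begins. This holds for $\Delta=2^{k_1}>L$. Assume that it holds for some $\Delta$. During this iteration the weights only grow, and in each call $(1+\gamma)\theta$ is at most the value that $\theta$ had when the iteration began. So all these calls are valid. The last call reports $\val_w(\theta,L')<1$ with $L'=L-k_2\gamma\Delta\geq L-\Delta/2$. Hence $\calP_w(\theta,L-\Delta/2)$ is empty, which completes the induction.

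At the end of the phase, $\calP_w(\theta,L-1)$ is empty, so every feasible walk has weight greater than $\theta$. Since $(1+\gamma)^{k_1k_2}\leq\exp(\e/2)\leq1+\e$, we have $\theta\geq(1+\e)\lambda$. Thus $w/\lambda$ is still a cut after $\lambda$ is increased. It is a cut at the start because $s\neq t$.
\end{proof}

By Lemma~\ref{lm:route}(a), every push has $\eta g_e/u_e\leq1$. Since $1+\e y\geq(1+\e)^y$ for $y\in[0,1]$, we always have
\begin{equation}
\label{eq:congestion}
w_0(1+\e)^{X_e/u_e}\leq w_e\leq W\qquad\text{for all }e .
\end{equation}

\begin{lemma}
\label{lm:count}
Algorithm~\ref{alg:main} stops after a small number of calls of $\mathsf{Route}$.
\end{lemma}

\begin{proof}
Let $C^*=\log_{1+\e}(W_{\max}/w_0)=O(\e^{-2}\log(2mU))$. Before the final push we have $W<W_{\max}$, and so $X_e\leq C^*u_e$ by \eqref{eq:congestion}.

Consider a stage with parameters $\theta,L',M$, and let $\bar w$ be the weights at its start. We claim that
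\[
\val_{\bar w}((1+\gamma)\theta,L'+\gamma\Delta)<2M .
\]
For the first stage of a given $\Delta$, this holds because $2M>mU$. For any other stage, it is the report that ended the previous stage.

By Lemma~\ref{lm:route}(c), and since $w\geq\bar w$, each push of the stage places an amount of at least $\gamma M/(4\rho)$ on walks in $\calP_{\bar w}((1+\gamma)\theta,L'+\gamma\Delta)$. Leave out the final push of the algorithm. By Lemma~\ref{lm:walk}, the remaining amounts together load each edge $e$ by at most $X_e\leq C^*u_e$. Dividing them by $C^*$ gives a feasible flow, so their total is less than $2MC^*$. Hence the stage has at most $8\rho C^*/\gamma+1$ pushes.

A phase has $k_1k_2$ stages. When a phase begins, any feasible path $P$ gives $\lambda\leq w(P)\leq W<W_{\max}$, by Lemma~\ref{lm:invariant}. So there are at most $C^*+1$ phases.
\end{proof}

We can now prove the main theorem.

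\begin{restated}[Restated]
In deterministic time $m^{1+o(1)}(\e^{-1}\log(2UL))^{O(1)}$, we can compute a feasible $L$-bounded flow $f$ and an explicit fractional $L$-bounded cut $y$ with $|f|\geq(1-\e)\sum_eu_ey_e\geq(1-\e)\OPT$. If $\OPT>0$, the flow is represented by a generator whose walk is rejected with probability at most $\e$.
\end{restated}

\begin{proof}
Run Algorithm~\ref{alg:main}. The weights are integers of size $O(W_{\max})$, and $\lambda$, $\theta$ and $L'$ arise from a small number of updates. So all of them have a small number of bits. The running time follows from Lemmas~\ref{lm:route} and~\ref{lm:count}.

Let $y$ be the recorded cut of least cost, and let $D\geq\OPT$ be its cost. Let $F_0$ be the sum of the recorded amounts, and let $C=\max_eX_e/u_e$ at the end. We join the recorded generators into one, by merging their sinks and adding a new source that sends $\eta/F_0$ to the source of each. The joint generator has loads $X_e/F_0$. Together with $F=F_0/C$, it therefore represents a feasible $L$-bounded flow $f$. Every call has $L'+\gamma\Delta\leq L$. So by Lemma~\ref{lm:route}(b), the walk is rejected with probability at most $\delta\leq\e$, and $|f|\geq(1-\e)F$.

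It remains to compare $F$ with $D$. In each push we have $\theta\leq(1+\e)^2\lambda$. We also have $mU\leq\e^2\eta\lambda$, because $\eta\geq1/\rho$ and $\lambda\geq w_0$. By Lemma~\ref{lm:route}(a), the push increases $W$ by at most
\[
\e\eta(1+\delta)\theta+mU\leq\e\eta\lambda\bigl((1+\e)^3+\e\bigr)\leq\e(1+5\e)\,\eta\,\frac WD ,
\]
where the last step uses $D\leq W/\lambda$. Initially $W\leq mUw_0$. So at the end
\[
\ln(W/w_0)\leq\ln(mU)+\e(1+5\e)F_0/D .
\]
The stopping rule gives $\ln(mU)\leq\e\ln(W/w_0)$, and \eqref{eq:congestion} gives $\ln(W/w_0)\geq C\ln(1+\e)\geq\e(1-\e)C$. Hence
\[
F=\frac{F_0}{C}\geq\frac{(1-\e)^2}{1+5\e}\,D\geq(1-7\e)D .
\]
Thus $|f|\geq(1-8\e)D$. Running the algorithm with $1/\ceil{8/\e}$ in place of $\e$ proves the theorem.
\end{proof}

\appendix

\section{Extensions}
\label{sec:extend}

This appendix proves Corollary~\ref{cor:extend}.

\topic{Undirected Graphs and Vertex Capacities}
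Replace an undirected edge $e=\{v,v'\}$ by two new vertices $a,b$, an edge $(a,b)$ of length $\ell_e$, and edges $(v,a)$, $(v',a)$, $(b,v)$, $(b,v')$ of length $0$. Give all five edges capacity $u_e$. Replace a capacitated vertex by an edge of length $0$ and the same capacity, from its entering side to its leaving side. Both standard reductions preserve feasible $L$-bounded flows and increase the size by a constant factor. The cut value of an original edge or vertex is the sum of $y$ over the edges that replace it.

\topic{Several Commodities}
Suppose that commodity $i$ has terminals $s_i\neq t_i$ and a bound $L_i\leq L$, and that we maximize the total value under shared capacities. A fractional cut must now cover the feasible walks of all commodities. Discard the commodities that have no feasible path, and define $k_1$, $\gamma$ and $\rho$ from $L$. In each phase, we reset $\theta$ and run the loop over $\Delta$ once for each commodity, with $s_i,t_i,L_i$ in place of $s,t,L$. Only then do we increase $\lambda$.

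Weights never decrease, so what Lemma~\ref{lm:invariant} proves for one commodity stays true while the others are handled. The bounds in Lemma~\ref{lm:count} on the pushes per stage and on the number of phases are unchanged, and so is the final calculation. Only the number of stages per phase grows, by a factor of $k$.

\topic{Explicit Paths for Unit Capacities}
Assume that $\OPT>0$, and take the generator and the number $F$ from Theorem~\ref{thm:main}. Since $\OPT\geq1$ and $\sum_eg_e\geq1$, we have $1/2\leq F\leq m$. Draw $T=\ceil{cF\e^{-2}\ln(2m)}$ independent walks, where $c$ is a large constant. Discard the walks longer than $L$, delete the cycles of the others, and put the amount $F/((1+\e)T)$ on each resulting path.

A walk uses a given edge with probability at most $g_e\leq1/F$, and it is discarded with probability at most $\e$. By Chernoff bounds, with high probability no edge lies on more than $(1+\e)T/F$ of the paths, and at most $2\e T$ walks are discarded. The flow is then feasible, and its value is at least $(1-3\e)F\geq(1-4\e)\OPT$.

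Each walk uses three arcs that are not mapped to edges, so its expected number of steps is at most $3+\sum_eg_e\leq3+m/F$. The expected total number of steps is therefore $O(m\e^{-2}\log(2m))$, and each step needs one binary search among the outgoing arcs. Replacing $\e$ by $\e/4$ completes the proof.

\end{document}
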